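\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\cX}{{\mathscr X}}
\newcommand{\gH}{{\mathfrak H}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\gu}{{\mathfrak u}}
\newcommand{\wt}{\widetilde}
\newcommand{\IV}{\mathrm{IV}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{expl}[thm]{Example}

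\begin{document}
\title{Tube domains realized by Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $X$ be a Calabi--Yau manifold of dimension $n$, that is, a smooth projective variety with trivial canonical bundle and $h^i(\cO_X)=0$ for $0<i<n$. As a rule, the periods of the deformations of $X$ fill a transcendental subvariety of the period domain. In a few cases they fill a Hermitian symmetric domain. Gross~\cite{Gro} attached to every tube domain $D$ of rank $n$ a canonical real variation of Hodge structure $\VV_D$ of weight $n$ with $h^{n,0}=1$, and raised the problem of finding it in geometry. Which of the $\VV_D$ come from families of Calabi--Yau manifolds is a question discussed in~\cite{SZ,Tod,GSSZ,FL}.

In weight three there are four irreducible tube domains, of dimensions $6$, $9$, $15$ and $27$. The reducible ones are $\gH^3$ and the infinite series
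\begin{equation}\label{series}
\gH\times \IV_m,\qquad m\ge 3,
\end{equation}
where $\gH$ is the upper half plane and $\IV_m$ is the $m$-dimensional domain of type IV. Over~\eqref{series}, the variation $\VV_D$ is the tensor product of the $H^1$ of an elliptic curve and a weight two Hodge structure with Hodge numbers $(1,m,1)$. The threefolds of Borcea~\cite{Bor} and Voisin~\cite{Voi} realize it for $m\le 19$. For $m\le 10$ they do so in complete families, see~\cite{Roh,GvG}. Hodge theory alone puts no restriction on $m$, and the Betti numbers of Calabi--Yau threefolds are not known to be bounded. As far as we know, no member of the series had been excluded.

We show that $19$ is the exact bound, in every dimension, when the arithmetic group has maximal rational rank. The reason is that the abstract weight two factor of $H^n(X)$ must be the cohomology of an actual surface. To find that surface, we keep the weight two factor fixed and send the remaining factors to a cusp. The surface then appears as a stratum of a minimal model of the degeneration.

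The link between such strata and limit Hodge structures is not new. It rests on Koll\'ar's theory of sources~\cite{Kol} and on~\cite{Ste,KLSV}, and it is developed in much greater generality in~\cite{BFMT}. We include a proof of the statement that we need (Proposition~\ref{prp:stratum}). For threefolds, the presence of a $K3$ surface in degenerations of this kind has also been argued on physical grounds~\cite{HMWW}. Our contribution is the application to the realization problem, and to the non-rigid families studied by Viehweg and Zuo~\cite{VZ2}.

\subsection{Main results}
Let $D$ be a tube domain of rank $n$, possibly reducible. Let $G$ be a simply connected semisimple $\QQ$-group such that $G(\RR)$ has no compact factors and has symmetric space $D$. For a neat arithmetic subgroup $\Gamma\subset G(\QQ)$, the variation $\VV_D$ descends to $\Gamma\backslash D$.

\begin{dfn}
A \emph{realization} of $\VV_D$ consists of a smooth projective family $f\colon\cX\to S$ of $n$-dimensional manifolds with trivial canonical bundle, a dominant morphism $\varphi\colon S\to\Gamma\backslash D$, and an inclusion of real variations of Hodge structure $\varphi^*\VV_D\subset R^nf_*\RR$. It is \emph{split} if the $\QQ$-rank of $G$ equals its real rank $n$.
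\end{dfn}

\begin{thm}\label{thm:first}
Let $D$ be a tube domain.
\begin{enumerate}
\item If $\VV_D$ has a split realization, then every irreducible factor of $D$ of type IV has dimension at most $19$.
\item Suppose that all irreducible factors of $D$ have rank at most two. Then $\VV_D$ has a split realization by Calabi--Yau manifolds if and only if each factor has dimension at most $19$.
\end{enumerate}
\end{thm}

Next we consider Calabi--Yau threefolds whose whole moduli space is locally symmetric (see Definition~\ref{dfn:locsym}).

\begin{thm}\label{thm:second}
Let $X$ be a Calabi--Yau threefold with locally symmetric moduli and non-zero Yukawa coupling. Suppose that the associated domain $D$ is reducible and that $h^{2,1}(X)\ge 4$. If $X$ has a large complex structure limit, or if $h^{2,1}(X)$ is even, then
\begin{equation*}
h^{2,1}(X)\le 20 .
\end{equation*}
Moreover, for a very general deformation $X'$ of $X$ there are an elliptic curve $E$ and a projective $K3$ surface $Z$ such that
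\begin{equation}\label{product}
H^3(X';\QQ)\cong H^1(E;\QQ)\otimes T(Z)
\end{equation}
as rational Hodge structures. Here $T(Z)$ is the transcendental part of $H^2(Z;\QQ)$.
\end{thm}

\begin{crl}\label{crl:bound}
Let $X$ be a Calabi--Yau threefold with locally symmetric moduli and with a large complex structure limit. Then either $h^{2,1}(X)\le 20$, or $h^{2,1}(X)=27$ and $D$ is the exceptional tube domain.
\end{crl}

Our last result does not involve symmetric domains. A family of Calabi--Yau manifolds over a curve is rigid if it has a point of maximally unipotent monodromy, see~\cite{LTYZ,VZ1}. In general it can be deformed while the base curve is kept fixed. In Subsection~\ref{subsec:weight} we attach to a degeneration of $n$-folds a weight $w\in\{0,\ldots,n\}$, which vanishes exactly when the monodromy is maximally unipotent.

\begin{thm}\label{thm:third}
Let $C$ be a smooth curve, and let $f\colon\cX\to C\times S$ be a smooth projective family of manifolds with trivial canonical bundle. Suppose that the Kodaira--Spencer map in the directions of $S$ is injective at some point. Suppose also that, for some $s\in S$, the family over $C\times\{s\}$ has weight $w\le 2$ at a puncture of $C$. Then
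\begin{equation*}
\dim S\le
\begin{cases}
19 & \text{if $w=2$,}\\
1 & \text{if $w=1$,}\\
0 & \text{if $w=0$.}
\end{cases}
\end{equation*}
\end{thm}

For threefolds, $w\le 2$ means that the puncture is at infinite Weil--Petersson distance~\cite{Wan}. Hence a family of Calabi--Yau threefolds with such a puncture has at most $19$ deformation parameters. This bound is attained (Example~\ref{expl:sharp}).

These results fall short of a complete solution of the realization problem. We do not decide the case of the irreducible domains of rank at least three, nor that of arbitrary rational forms. We obtain no bound for threefolds with vanishing Yukawa coupling, whose periods lie in a complex ball. For complete families over~\eqref{series}, the range $12\le h^{2,1}\le 20$ remains open.

\subsection{Organization of the paper}
In Section~\ref{sec:degen} we bound the transcendental part of a degeneration of weight at most two. In Section~\ref{sec:tube} we construct such degenerations from a realization of $\VV_D$, and we prove Theorem~\ref{thm:first}. Theorem~\ref{thm:second} and Corollary~\ref{crl:bound} are proved in Section~\ref{sec:threefolds}, and Theorem~\ref{thm:third} in Section~\ref{sec:nonrigid}.

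\subsection{Conventions}
Varieties and families are algebraic over $\CC$. Bases of families are smooth, connected and quasi-projective, and fibres are connected. A \emph{constituent} of a rational mixed Hodge structure is a simple subquotient. For a smooth projective variety $Z$ of dimension $w$, we let $T(Z)$ be the smallest rational Hodge substructure of $H^w(Z;\QQ)$ whose complexification contains $H^{w,0}(Z)$.

\section{Degenerations of manifolds with trivial canonical bundle}\label{sec:degen}

\subsection{The weight of a degeneration}\label{subsec:weight}
By a \emph{degeneration} we mean a smooth projective family $f$ of $n$-dimensional manifolds with trivial canonical bundle over $C\setminus\{0\}$, where $C$ is a smooth curve. After a finite base change, the monodromy around $0$ is unipotent. We let $N$ be its logarithm on $H^n$, and we let $H_{\lim}$ be the limit mixed Hodge structure~\cite{Sch}, with Deligne splitting $\bigoplus I^{p,q}$.

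Both $F^nH_{\lim}$ and $\Gr_F^0H_{\lim}$ have dimension one. Thus $F^nH_{\lim}=I^{n,k}$ for a unique $0\le k\le n$. This line is primitive, because $I^{n+1,k+1}=0$. Hence $k$ is the largest integer such that $N^kF^nH_{\lim}\ne0$, and
\begin{equation}\label{lowline}
N^kF^nH_{\lim}=I^{n-k,0}.
\end{equation}

\begin{dfn}
The \emph{weight} of $f$ is $w:=n-k$. We let $T(f)$ be the smallest rational Hodge substructure of $\Gr^W_wH_{\lim}$ whose complexification contains the image of the line~\eqref{lowline}.
\end{dfn}

By Hodge symmetry, $w$ is the only integer $q$ with $I^{q,0}\neq 0$, and also the only one with $I^{0,q}\ne0$. The Hodge structure $\Gr^W_wH_{\lim}$ is polarizable and has $h^{w,0}=1$, so $T(f)$ is simple. It is the only constituent of $H_{\lim}$ with non-zero $\Gr_F^0$. Neither $w$ nor $T(f)$ is affected by a finite base change.

\subsection{Minimal models and their strata}\label{subsec:models}
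We will use three known results.
\begin{enumerate}
\item[(a)] After a finite base change, and after shrinking $C$, a degeneration extends to a flat projective family $\cX\to C$ with the following properties: the central fibre $Y=\bigcup_i Y_i$ is reduced, the pair $(\cX,Y)$ is dlt, and $K_{\cX}+Y\sim_{\QQ}0$. This is semistable reduction followed by~\cite[Theorem~1.1]{Fuj}.
\item[(b)] An intersection of $a+1$ distinct components of $Y$ is a disjoint union of normal varieties of dimension $n-a$, called \emph{strata}. Each stratum $Z$ carries an effective $\QQ$-divisor $\Delta_Z$ such that $(Z,\Delta_Z)$ is dlt and $K_Z+\Delta_Z\sim_{\QQ}0$. In particular $Z$ has rational singularities. See~\cite[Theorems~4.16 and~4.19]{Kol}.
\item[(c)] The specialization map $H^n(Y;\QQ)\to H_{\lim}$ is a morphism of mixed Hodge structures, and it is an isomorphism on $\Gr_F^0$. See~\cite[Theorem~1.2]{KLSV}, which rests on~\cite{Ste}.
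\end{enumerate}

\begin{prp}\label{prp:stratum}
Let $f$ be a degeneration of weight $w$. There is a normal projective variety $Z$ of dimension $w$, with canonical singularities and $K_Z\sim0$, such that $T(f)\cong T(\wt Z)$ for a resolution $\wt Z\to Z$.
\end{prp}

\begin{proof}
Choose a model as in~(a). By~(c), the image of $H^n(Y;\QQ)$ in $H_{\lim}$ has non-zero $\Gr_F^0$. Hence $T(f)$ is a constituent of $H^n(Y;\QQ)$. The closed cover of $Y$ by its components gives a spectral sequence of mixed Hodge structures
\begin{equation*}
E_1^{a,b}=\bigoplus_{i_0<\cdots<i_a}H^b(Y_{i_0}\cap\cdots\cap Y_{i_a};\QQ)\ \Longrightarrow\ H^{a+b}(Y;\QQ).
\end{equation*}
By~(b), the strata that contribute to $E_1^{n-b,b}$ have dimension $b$. Therefore $T(f)$ is a constituent of $H^b(Z;\QQ)$ for some $b$ and some stratum $Z$ of dimension $b$.

Let $\wt Z\to Z$ be a projective resolution. Rational singularities are Du Bois, hence
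\begin{equation*}
\Gr_F^0H^b(Z;\CC)=H^b(Z,\cO_Z)=H^b(\wt Z,\cO_{\wt Z})=\Gr_F^0H^b(\wt Z;\CC).
\end{equation*}
So the kernel of $H^b(Z;\QQ)\to H^b(\wt Z;\QQ)$ has vanishing $\Gr_F^0$. It follows that $T(f)$ is a constituent of the pure Hodge structure $H^b(\wt Z;\QQ)$. In particular $b=w$ and $H^w(Z,\cO_Z)\ne0$.

By Serre duality, $K_Z$ is linearly equivalent to an effective divisor. Since $K_Z+\Delta_Z\sim_{\QQ}0$ and $\Delta_Z\ge0$, we get $K_Z\sim0$ and $\Delta_Z=0$. Thus $Z$ is klt with Cartier canonical divisor, and so it has canonical singularities. Consequently $h^{0,w}(\wt Z)=1$. The only constituent of $H^w(\wt Z;\QQ)$ with non-zero $\Gr_F^0$ is then $T(\wt Z)$, which must be isomorphic to $T(f)$.
\end{proof}

\begin{crl}\label{crl:surface}
Let $f$ be a degeneration of weight $w$.
\begin{enumerate}
\item If $w=2$, then $T(f)\cong T(Z)$ for a projective $K3$ surface $Z$. In particular $\dim T(f)\le21$ and $h^{1,1}(T(f))\le19$.
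\item If $w=1$, then $T(f)$ is the first cohomology of an elliptic curve.
\end{enumerate}
\end{crl}

\begin{proof}
For $w=2$, the minimal resolution of the variety in Proposition~\ref{prp:stratum} has trivial canonical bundle. It is therefore a $K3$ surface or an abelian surface, and in the second case we replace it by its Kummer surface. The bounds hold because a projective $K3$ surface has $b_2=22$ and positive Picard number. For $w=1$, the variety in Proposition~\ref{prp:stratum} is a smooth curve of genus one.
\end{proof}

\section{Tube domains with a factor of type IV}\label{sec:tube}

\subsection{Set up}
We recall the facts that we need from~\cite{Gro,FL}. The variation $\VV_D$ is associated to an absolutely irreducible real representation $V$ of $G_{\RR}$. For a product of domains it is the exterior tensor product of the variations of the factors.

The only tube domain of rank one is $\gH$, and there $V$ is the standard representation of $\SL_2$. The irreducible tube domains of rank two are the $\IV_m$ with $m\ge3$, and there $V$ is the standard representation of $\Spin(2,m)$, of dimension $m+2$. The domain $\IV_m$ is an open subset of the quadric of isotropic lines in $V_{\CC}$. For $z\in\IV_m$ we let $\sigma_z$ be a generator of the corresponding line, which is the $(2,0)$ part of the Hodge structure $V_z$.

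\subsection{Modular curves with maximally unipotent monodromy}

\begin{lmm}\label{lmm:modular}
Let $D'$ be a tube domain of rank $r\ge1$, with $\QQ$-group $G'$ of $\QQ$-rank $r$, and let $V'$ be the representation underlying $\VV_{D'}$. Let $O\subset D'$ be a non-empty open set. There exist a homomorphism $\rho\colon\SL_2\to G'$ over $\QQ$ and a $\rho$-equivariant holomorphic map $j\colon\gH\to D'$ such that $j(\gH)$ meets $O$, and such that
$N':=d\rho\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$
satisfies $(N')^r\ne0$ on $V'$.
\end{lmm}

\begin{proof}
We use the standard description of tube domains, see~\cite[Chapter~III]{AMRT}. Since the rational and real ranks agree, $D'$ has a rational boundary component of dimension zero. Its stabilizer gives a grading
\begin{equation*}
\Lie G'=\gu^-\oplus\mathfrak l\oplus\gu
\end{equation*}
over $\QQ$, by the eigenvalues $-2,0,2$ of a rational element $h$. We have $D'=\gu_{\RR}+i\Omega$ for an open cone $\Omega\subset\gu_{\RR}$, which is homogeneous under the Levi subgroup.

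Every $N'\in\Omega$ belongs to an $\mathfrak{sl}_2$-triple $(N',h,N^-)$, and the map $\tau\mapsto\tau N'$ is equivariant for the associated homomorphism from $\SL_2$. Indeed, for the base point of $\Omega$ this map is the diagonal of a maximal polydisc, and the general case follows by homogeneity. Choose $N'$ rational. Then $N^-$ is rational too, because it is determined by $N'$ and $h$. This defines $\rho$ and $j$.

The Cayley transform conjugates $h$ to the operator which acts by $p-q$ on the $(p,q)$ part of $V'_{\CC}$. So $r$ is an eigenvalue of $h$ on $V'$, and $(N')^r\ne0$.

Lastly, $G'(\QQ)$ is dense in $G'(\RR)$, which acts transitively on $D'$. Replacing $(\rho,j)$ by $(g\rho g^{-1},g\circ j)$ for a suitable $g\in G'(\QQ)$, we arrange that $j(\gH)$ meets $O$.
\end{proof}

\subsection{Isolating the weight two factor}\label{subsec:isolate}
In this subsection we fix a realization $(f,\varphi)$ of $\VV_D$, and we make the following assumption:
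\begin{equation}\label{hyp}
\begin{gathered}
D=D'\times D'',\qquad D''=\IV_m,\qquad G=G'\times G''\ \text{ over $\QQ$,}\\
\text{and the $\QQ$-rank of $G'$ equals the rank $n-2\ge1$ of $D'$.}
\end{gathered}
\end{equation}
We write $V=V'\otimes V''$ accordingly. Replacing $\Gamma$ by a subgroup of finite index and $S$ by a connected finite \'etale cover, we may assume that $\Gamma=\Gamma'\times\Gamma''$.

Let $U\subset\Gamma\backslash D$ be a non-empty Zariski open subset contained in $\varphi(S)$. Let $D''_0$ be the set of $z\in D''$ such that $D'\times\{z\}$ meets the inverse image of $U$. It is the complement of a proper closed analytic subset of $D''$.

\begin{lmm}\label{lmm:isolate}
For every $z\in D''_0$ there is a degeneration $f_z$, obtained by pulling back $f$ to a curve, with the following properties.
\begin{enumerate}
\item The logarithm of its monodromy acts on $V$ as $N'\otimes1$, and the image of $(N')^{n-2}$ is a line $\RR e\subset V'$.
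\item The contribution of $\VV_D$ to $\Gr^W_2H_{\lim}\otimes\RR$ is $e\otimes V''$, with the Hodge structure of $V''_z$.
\item The weight of $f_z$ is $2$, and $e\otimes\sigma_z\in T(f_z)_{\CC}$.
\end{enumerate}
\end{lmm}

\begin{proof}
Apply Lemma~\ref{lmm:modular} to the open set of $x\in D'$ such that $(x,z)$ lies over $U$. Let $M$ be the quotient of $\gH$ by a neat arithmetic subgroup of $\SL_2(\QQ)$ contained in $\rho^{-1}(\Gamma')$. The map $\tau\mapsto(j(\tau),z)$ induces a map $M\to\Gamma\backslash D$, which is algebraic by Borel's theorem. Its image meets $U$, so the fibre product of $M$ and $S$ over $\Gamma\backslash D$ contains a curve dominating $M$. Pull back $f$ to the normalization of this curve, and choose a puncture lying over the cusp $i\infty$. After a base change which makes the monodromy unipotent, we obtain $f_z$.

Along this curve $\VV_D$ is the tensor product of the pull-back of $\VV_{D'}$ and the constant Hodge structure $V''_z$. It is a direct summand of the real cohomology of the fibres, since the latter is polarizable. Hence $V'_{\lim}\otimes V''_z$ is a direct summand of the real mixed Hodge structure $H_{\lim}\otimes\RR$.

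The logarithm $N'$ of the monodromy on $V'$ is a positive multiple of the operator in Lemma~\ref{lmm:modular}, so $(N')^{n-2}\ne0$. Since $\VV_{D'}$ is effective of weight $n-2$, the image of $(N')^{n-2}$ is the lowest step $W_0V'_{\lim}$ of the weight filtration, and it has type $(0,0)$. It is a line, because $\dim\Gr_F^0V'_{\lim}=1$. This proves Items~(1) and~(2).

The class $e\otimes\sigma_z$ is a non-zero class of type $(2,0)$ in $\Gr_2^WH_{\lim}$. Item~(3) follows by Subsection~\ref{subsec:weight}.
\end{proof}

\begin{prp}\label{prp:nineteen}
If~\eqref{hyp} holds, then $m\le19$.
\end{prp}

\begin{proof}
Fix $s_0\in S$, and let $H:=H^n(f^{-1}(s_0);\QQ)$. For each $z\in D''_0$, choose $f_z$ as in Lemma~\ref{lmm:isolate}. Identify the rational vector space underlying its limit Hodge structure with $H$, by parallel transport along a path in $S$. We obtain three data:
\begin{itemize}
\item an embedding $V\subset H_{\RR}$, which is the composition of a fixed embedding with an element of $\Gamma$;
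\item a nilpotent endomorphism $N$ of $H$, which determines the weight filtration $W$;
\item a rational subspace $T(f_z)\subset\Gr^W_2H$.
\end{itemize}
There are only countably many possible triples. The first two entries of a triple determine the embedding $V''\to\Gr_2^WH_{\RR}$, $v\mapsto e\otimes v$, up to a scalar. So each triple determines a linear subspace
\begin{equation*}
L:=\{v\in V''_{\CC}\mid e\otimes v\in T(f_z)_{\CC}\}.
\end{equation*}
By Item~(3) of Lemma~\ref{lmm:isolate}, every $\sigma_z$ with $z\in D''_0$ lies in one of these subspaces. A non-empty open subset of a smooth quadric of positive dimension is not covered by countably many hyperplanes. Hence $L=V''_{\CC}$ for some $z$. For that $z$, Corollary~\ref{crl:surface} gives
\begin{equation*}
m+2=\dim V''\le\dim T(f_z)\le21.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of the first main result}\label{subsec:firstproof}
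We begin with Item~(1) of Theorem~\ref{thm:first}. The $\QQ$-rank of a $\QQ$-simple group is at most the real rank of each of its real simple factors. Since the realization is split, every simple factor of $G_{\RR}$ is therefore defined over $\QQ$, with $\QQ$-rank equal to its real rank.

Let $\IV_m$ be a factor of $D$. If $n\ge3$, then~\eqref{hyp} holds and Proposition~\ref{prp:nineteen} applies. If $n=2$, the fibres of $f$ are projective $K3$ surfaces or abelian surfaces. Their transcendental parts have dimension at most $21$ and contain $\sigma_z$, and the countability argument of Proposition~\ref{prp:nineteen} again gives $m\le19$.

It remains to prove the existence statement in Item~(2). We use the construction of Borcea and Voisin, as iterated by Cynk and Hulek~\cite[Proposition~2.1]{CH}. Let $X_1,X_2$ be Calabi--Yau manifolds of dimensions $n_1,n_2$. Let $\iota_1,\iota_2$ be involutions which act by $-1$ on the top forms, and whose fixed loci are smooth divisors or empty. Blow up the fixed locus of $\iota_1\times\iota_2$ in $X_1\times X_2$, and take the quotient. The result is a Calabi--Yau manifold $X$, and $\iota_1\times1$ induces on it an involution of the same kind. Writing a minus sign for anti-invariant parts, we have
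\begin{equation}\label{kunneth}
H^{n_1}(X_1;\QQ)^-\otimes H^{n_2}(X_2;\QQ)^-\subset H^{n_1+n_2}(X;\QQ)^-.
\end{equation}
The construction can be carried out in families. By~\eqref{kunneth}, it suffices to give a split realization of each irreducible factor of $D$ in the anti-invariant cohomology of a family with such an involution.

For $\gH$ we take a universal elliptic curve, with the involution $-1$. Now let $3\le m\le19$. By Nikulin's classification~\cite{Nik}, there are $K3$ surfaces with a non-symplectic involution whose invariant lattice has rank $20-m$. The anti-invariant lattice $\Lambda$ has signature $(2,m)$, and the moduli space of these pairs dominates an arithmetic quotient of the period domain $\IV_m$ of $\Lambda$. After passing to a suitable cover, we get a realization with group $\Spin(\Lambda_{\QQ})$.

We must check that $\Lambda_{\QQ}$ has Witt index two. For $m\ge5$ this follows by applying Meyer's theorem twice. For $m=3,4$ we choose the involutions with Nikulin invariants $(17,1,1)$ and $(16,2,1)$. For these, $\Lambda$ is the sum of two hyperbolic planes and $\langle-2\rangle^{\oplus(m-2)}$. \qed

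\section{Threefolds with locally symmetric moduli}\label{sec:threefolds}

\subsection{Set up}

\begin{dfn}\label{dfn:locsym}
A Calabi--Yau threefold $X$ has \emph{locally symmetric moduli} if it is a fibre of a smooth projective family $f\colon\cX\to S$ with the following properties.
\begin{enumerate}
\item The Kodaira--Spencer map is surjective.
\item There is a dominant morphism $\varphi\colon S\to\Gamma\backslash D$ such that $R^3f_*\QQ$ is the pull-back of a $G(\RR)$-equivariant variation of Hodge structure on $D$. Here $G$ is a simply connected semisimple $\QQ$-group acting on $H:=H^3(X;\QQ)$ with finite kernel, $D$ is its symmetric space, assumed to be Hermitian, and $\Gamma$ is a neat arithmetic subgroup.
\end{enumerate}
We say that $X$ has a \emph{large complex structure limit} if $f$ can be chosen so that its pull-back to some curve has a degeneration with $N^3\ne0$.
\end{dfn}

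At a point of $D$ write $\Lie G_{\CC}=\gp^+\oplus\mathfrak k\oplus\gp^-$, where $\gp^-$ maps $H^{p,q}$ to $H^{p-1,q+1}$. The line $H^{3,0}$ is stable under $\mathfrak k$ and is killed by $\gp^+$. It therefore generates an irreducible representation
\begin{equation*}
H_+=\bigoplus_{a\ge0}(\gp^-)^a\cdot H^{3,0}\subset H_{\CC}.
\end{equation*}
Contraction with a holomorphic three-form identifies $H^1(X,T_X)$ with $H^{2,1}$. Hence $H_+$ contains $H^{2,1}$. It contains $H^{0,3}$ if and only if the Yukawa coupling is non-zero.

\subsection{Structure of the variation}
The next lemma is a form of the classification in~\cite{Gro,FL}, adapted to complete families.

\begin{lmm}\label{lmm:structure}
Suppose that the Yukawa coupling is non-zero. Then $H_{\CC}$ is irreducible, $G_{\RR}$ has no compact factors, and $\dim D=h^{2,1}(X)$. If moreover $D$ is reducible and $h^{2,1}(X)\ge4$, then
\begin{equation*}
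D=\gH\times\IV_m,\qquad m=h^{2,1}(X)-1,\qquad R^3f_*\RR\cong\varphi^*\VV_D,
\end{equation*}
and the corresponding decomposition $G=G'\times G''$ is defined over $\QQ$.
\end{lmm}

\begin{proof}
Both $H_+$ and its complex conjugate are irreducible and contain $H^{0,3}$, so they are equal. Since $H_+$ contains $H^{3,0}\oplus H^{2,1}$, we get $H_+=H_{\CC}$.

Write $H_{\CC}=\bigotimes_iV_i$ and $H^{3,0}=\bigotimes_iL_i$, according to the simple factors $G_i$ of $G_{\RR}$. A compact factor would preserve the line $L_i$. It would then act trivially, which is excluded. For each $i$ we have
\begin{equation*}
V_i=\bigoplus_{a=0}^{\ell_i}(\gp_i^-)^a\cdot L_i,\qquad \ell_i\ge1,\qquad \sum_i\ell_i=3 .
\end{equation*}
The last summand of $V_i$ is a line, because $h^{0,3}=1$. The summand with $a=1$ has dimension $\dim D_i$, because $\gp_i^-$ is an irreducible $\mathfrak k$-module. Hence $\dim D=h^{2,1}(X)$, and $\ell_i=1$ forces $D_i=\gH$.

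Suppose that $D$ is reducible and $\dim D\ge4$. Then there are exactly two factors, with $\ell_1=1$ and $\ell_2=2$. The graded pieces of $V_2$ have dimensions $(1,m,1)$, where $m=\dim D_2\ge3$. Since $H_{\CC}$ and $V_1$ are symplectic, $V_2$ is orthogonal. The orbit of $L_2$ in $\PP(V_2)$ is the compact dual of $D_2$. It has dimension $m$ and lies in the quadric of isotropic lines, so it is that quadric. Therefore $D_2=\IV_m$, and $V_2$ is the standard representation.

An absolutely irreducible real representation is determined by its complexification, so $R^3f_*\RR\cong\varphi^*\VV_D$. Finally, the two factors of $G$ are not isomorphic over $\CC$, and hence each is defined over $\QQ$.
\end{proof}

\subsection{Proof of the second main result}
Let $X$ be as in Theorem~\ref{thm:second}, and keep the notation of Lemma~\ref{lmm:structure}. We claim that $G'\cong\SL_2$ over $\QQ$.

Suppose first that $X$ has a large complex structure limit. The logarithm of its monodromy is an element $N=(N',N'')$ of $\Lie G'\oplus\Lie G''$, defined over $\QQ$. By the monodromy theorem, $(N'')^3=0$ on the weight two variation $V''$. Since $N^3\neq0$, we have $N'\ne0$. So $G'$ is an isotropic form of $\SL_2$, and the claim follows.

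Suppose instead that $h^{2,1}(X)$ is even. Then $m$ is odd, so $G''$ is of type $B$. It is therefore the spin group of a rational quadratic space $V''_{\QQ}$. The space $\Hom_{G''}(V''_{\QQ},H)$ is a non-trivial two-dimensional rational representation of $G'$, and the claim follows again.

Thus~\eqref{hyp} holds. Proposition~\ref{prp:nineteen} gives $h^{2,1}(X)=m+1\le20$.

Since $G'=\SL_2$, we have $H=\QQ^2\otimes V''_{\QQ}$, where $V''_{\QQ}=\Hom_{G'}(\QQ^2,H)$. The rational Hodge structure at $(\tau,z)\in D$ is $H^1(E_\tau;\QQ)\otimes V''_{\QQ,z}$, where $E_\tau$ is the elliptic curve with period $\tau$. For a very general fibre $X'$, the point $z$ belongs to $D''_0$, and $\sigma_z$ lies in no proper rational subspace. By Lemma~\ref{lmm:isolate} we get
\begin{equation*}
T(f_z)=\Gr^W_2H_{\lim}\cong V''_{\QQ,z}.
\end{equation*}
Now~\eqref{product} follows from Corollary~\ref{crl:surface}. \qed

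\begin{proof}[Proof of Corollary~\ref{crl:bound}]
At a large complex structure limit we have $N^3F^3H_{\lim}=I^{0,0}\ne0$. This line lies in $H_+$ and maps isomorphically to $\Gr^0_FH_{\lim}$. Hence the variation $H_+$ has a non-zero $(0,3)$ part, which means that the Yukawa coupling is non-zero.

If $D$ is reducible, either $h^{2,1}(X)\le3$ or Theorem~\ref{thm:second} applies. Suppose that $D$ is irreducible. By Lemma~\ref{lmm:structure}, $H_{\CC}$ is irreducible. By~\cite[Corollary~2.29]{FL}, an absolutely irreducible equivariant variation of weight three with $h^{3,0}=1$ over an irreducible domain is either the symmetric cube of $\VV_{\gH}$, or $\VV_D$ for a tube domain $D$ of rank three. So $h^{2,1}(X)=\dim D$ is one of $1,6,9,15,27$, and the last value belongs to the exceptional domain.
\end{proof}

\section{Non-rigid families}\label{sec:nonrigid}

\subsection{Proof of the third main result}
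Let $f$ be as in Theorem~\ref{thm:third}, with fibres of dimension $n$. By Deligne's semisimplicity theorem~\cite{Del}, $R^nf_*\CC$ is a direct sum of complex variations of Hodge structure whose local systems are irreducible. Let $\VV$ be the summand containing $H^{n,0}$. On a product, such a variation is an exterior tensor product
\begin{equation*}
\VV=\VV_1\boxtimes\VV_2
\end{equation*}
of complex variations on the factors $C$ and $S$, see~\cite[\S3]{VZ1} and~\cite{VZ2}. Since $h^{n,0}=1$, the top Hodge bundles $L_i$ of the $\VV_i$ are line bundles, and $H^{n,0}=L_1\boxtimes L_2$.

Contraction with a holomorphic $n$-form identifies the Kodaira--Spencer map with the derivative of the line $H^{n,0}$. Hence there is a ball $B\subset S$ such that, after a flat trivialization of $\VV_2$ with fibre $V_2$, the map
\begin{equation}\label{immersion}
B\longrightarrow\PP(V_2),\qquad s\longmapsto L_2(s)
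\end{equation}
is an immersion.

After a base change on $C$, the monodromy around the given puncture is unipotent. For $s\in S$, let $f_s$ be the corresponding degeneration. On $\VV$ the logarithm of the monodromy is $N_1\otimes1$. We have $F^nH_{\lim}=v\otimes L_2(s)$, where $v$ spans the top step of the limit Hodge filtration of $\VV_1$. Therefore the weight $w$ of $f_s$ does not depend on $s$.

Over $B$ the rational cohomology, the operator $N$ and the weight filtration are constant. Put $u:=N_1^{n-w}v$. The map $x\mapsto u\otimes x$ embeds $V_2$ into $\Gr^W_wH_{\lim}\otimes\CC$. By~\eqref{lowline}, it sends $L_2(s)$ to the $(w,0)$ part of $T(f_s)$.

The space $\Gr_w^WH_{\lim}$ has countably many rational subspaces. So there is one, say $T$, such that
\begin{equation*}
\Sigma:=\{s\in B\mid T(f_s)=T\}
\end{equation*}
is not contained in a proper closed analytic subset of $B$. The condition $u\otimes L_2(s)\subset T_{\CC}$ is closed and analytic, and it holds on $\Sigma$. Hence it holds on all of $B$.

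Thus~\eqref{immersion} is an immersion of $B$ into $\PP(T_{\CC})$. By Griffiths transversality, at a point $s\in\Sigma$ its derivative takes values in $F^{w-1}T_{\CC}/F^wT_{\CC}$. Therefore
\begin{equation*}
\dim S\le h^{w-1,1}(T(f_s)).
\end{equation*}
By Corollary~\ref{crl:surface}, the right hand side is at most $19$ if $w=2$, and equals $1$ if $w=1$. It vanishes if $w=0$. \qed

\subsection{An example}

\begin{expl}\label{expl:sharp}
Let $C$ be a modular curve carrying a universal elliptic curve. Let $S$ be a $19$-dimensional variety parametrizing smooth plane sextics, with generically finite moduli map. Apply the construction of Subsection~\ref{subsec:firstproof} to the elliptic curves and to the double planes branched along the sextics. We get a family of Calabi--Yau threefolds over $C\times S$.

By~\eqref{kunneth} and the local Torelli theorem for $K3$ surfaces, its Kodaira--Spencer map is generically injective in the directions of $S$. The family has weight $2$ at every cusp of $C$. Hence the bound $19$ in Theorem~\ref{thm:third} is attained.
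\end{expl}

\end{document}
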